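\documentclass[11pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,times,mdframed}
\usepackage{enumitem}
\setlist[enumerate,1]{label=(\roman*),leftmargin=2.2em}
\setlist{nosep,topsep=0.2em}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{observation}[theorem]{Observation}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\hi}{\overline{p}}
\newcommand{\lo}{\underline{p}}

\title{Feasibility of Strictly $\Delta$-Modular IPs for Every Constant $\Delta$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
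\maketitle

\begin{abstract}
An integer program (IP) $\min\{c^\top x\colon Ax\le b,\ x\in\Z^n\}$ is strictly $\Delta$-modular if $A$ has rank $n$ and each of its non-zero $n\times n$ minors equals $\pm\Delta$. Such IPs are conjectured to be solvable in polynomial time for constant $\Delta$. This is known for $\Delta\le2$, and randomized algorithms decide feasibility for $\Delta\le4$.

We remove the restriction on $\Delta$ from the feasibility result: for every constant $\Delta$, a randomized algorithm decides feasibility in strongly polynomial time. For prime powers $\Delta$ we can also optimize. We solve totally unimodular IPs with a constraint in an abelian group of order $\Delta$ exactly if the objective is encoded in unary. For arbitrary objectives, this gives a fully polynomial randomized approximation scheme for the cost in excess of the LP value.
\end{abstract}

\section{Introduction}

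Integer programs $\min\{c^\top x\colon Ax\le b,\ x\in\Z^n\}$, with $A$ and $b$ integral, reduce to linear programs when $A$ is totally unimodular (TU). It is a well-known open question whether they remain tractable when $A$ is \emph{$\Delta$-modular} for a constant $\Delta$, meaning that $A$ has rank $n$ and no $n\times n$ minor exceeds $\Delta$ in absolute value. We study the case where $A$ is \emph{strictly $\Delta$-modular}, meaning that, in addition, each of these minors is $0$ or $\pm\Delta$. This case contains minimum cut, flow and bipartite matching problems with congruency constraints. N\"agele, N\"obel, Santiago, and Zenklusen singled it out as follows.

\begin{conjecture}[\cite{NNSZ}]\label{conj}
For each fixed $\Delta$, there is a polynomial-time algorithm for strictly $\Delta$-modular IPs.
\end{conjecture}

Artmann, Weismantel, and Zenklusen~\cite{AWZ} proved this for $\Delta=2$. Beyond that, randomized algorithms for the feasibility question were given for $\Delta=3$ by N\"agele, Santiago, and Zenklusen~\cite{NSZ} and for $\Delta=4$ in~\cite{NNSZ}. The latter paper also shows by an example that a key step of its method fails for $\Delta=5$. To our knowledge, feasibility has remained open for every $\Delta\ge5$, and optimization for every $\Delta\ge3$. Our main result settles feasibility, with randomization, for the whole range.

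\begin{theorem}\label{thm:main}
For every fixed $\Delta\ge1$, a randomized algorithm decides feasibility of strictly $\Delta$-modular IPs in strongly polynomial time, and returns a solution in the feasible case.
\end{theorem}

Our algorithms only return feasible solutions, and their failure probability can be made exponentially small. The exponent of the running time depends on $\Delta$ and is very large. For prime powers we can also handle the objective. Write $\mathrm{OPT}$ and $\mathrm{LP}$ for the optimal values of the IP and its linear relaxation.

\begin{theorem}\label{thm:approx}
Let $\Delta$ be a fixed prime power. Given $\varepsilon>0$ and a strictly $\Delta$-modular IP that has an optimal solution, a randomized algorithm finds a feasible $x$ with
\[
c^\top x-\mathrm{LP}\le(1+\varepsilon)(\mathrm{OPT}-\mathrm{LP})
\]
in time polynomial in the input size and $1/\varepsilon$.
\end{theorem}

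For integral $c$, this yields an optimal solution in polynomial time whenever $\mathrm{OPT}-\mathrm{LP}$ is polynomially bounded. We do not prove Conjecture~\ref{conj} itself. Three things are missing: derandomization, exact optimization of objectives encoded in binary, and optimization when $\Delta$ has two distinct prime factors.

\subsection{Group-constrained problems and proof strategy}

As in~\cite{NNSZ}, we work with the following problem.

\begin{mdframed}
\textbf{Group-Constrained TU Problem (GCTU):} Given a TU matrix $T\in\Z^{k\times n}$, vectors $b\in\Z^k$ and $c\in\mathbb{Q}^n$, a finite abelian group $G$, labels $\gamma\in G^n$, and a target $r\in G$, solve
\[
\min\{c^\top x\colon Tx\le b,\ \gamma^\top x=r,\ x\in\Z^n\}.
\]
The feasibility version ($c=0$) is called \textbf{GCTUF}.
\end{mdframed}

\begin{lemma}[{\cite[Section 2]{NNSZ}}]\label{lem:red}
Fix $\Delta$. From a strictly $\Delta$-modular IP one can compute, in strongly polynomial time, a non-singular $n\times n$ submatrix $A_0$ of $A$ and a GCTU problem with $|G|=\Delta$, matrix $AA_0^{-1}$, right-hand side $b$, and objective $c^\top A_0^{-1}$, such that $x\mapsto A_0x$ is a bijection between the feasible solutions of the two problems.
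\end{lemma}

Theorem~\ref{thm:main} is therefore immediate from the first of the next two results. Theorem~\ref{thm:approx} follows from the second by rounding.

\begin{theorem}\label{thm:feas}
For every fixed finite abelian group $G$, GCTUF has a strongly polynomial randomized algorithm.
\end{theorem}

\begin{theorem}\label{thm:opt}
For every fixed abelian group $G$ of prime power order, GCTU with $c\in\Z^n$ has a randomized algorithm whose running time is polynomial in the input size and $\|c\|_\infty$.
\end{theorem}

Like~\cite{AWZ,NSZ,NNSZ}, we start from Seymour's decomposition~\cite{Sey}. A part that is split off by a $3$-sum communicates with the rest through a point of a planar lattice, its \emph{position}. Its \emph{pattern} lists the group elements that it can contribute at each position. The algorithms of~\cite{NSZ,NNSZ} treat one $3$-sum at a time, and either find a solution or replace the smaller part by a linear pattern. We instead process a whole graphic or cographic block at once, together with all parts attached to it, and allow their patterns to be non-linear.

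Cographic blocks are handled by a Ramsey argument. The difficulty lies in graphic blocks, where the available algebraic algorithms control linear functions of a flow. We use them to find a flow that has the same linear statistics as an unknown solution, and in which each pair of a pattern and a position occurs either often or not at all. Positions that occur often let us adjust the label freely within some subgroup $H$, so it remains to show that the label is correct modulo $H$. This is easy for patterns that are used at an interior position. For the other patterns, we construct a small network on which the pattern becomes linear modulo $H$ along its boundary (Lemma~\ref{lem:gadget}). The construction rests on a structural result about TU systems (Theorem~\ref{thm:sides}).

\subsection{Further related work}

The two main types of base block were treated in~\cite{NSZ,NNSZ}. For network matrices, these papers optimize unary objectives by the randomized method of Camerini, Galbiati, and Maffioli~\cite{CGM}. For transposed network matrices, they decide feasibility for all groups, and optimize for prime power moduli using the work of N\"agele, Sudakov, and Zenklusen~\cite{NSuZ} on submodular minimization. We extend these three arguments to non-linear labels. A recent discussion of the obstacles posed by general moduli can be found in~\cite{NNZ}. A separate line of work bounds all subdeterminants and restricts the structure of the matrix~\cite{FJWY,AFJ,FGH}. A deterministic algorithm for bipartite exact matching was announced in~\cite{Du}. It would not directly derandomize our results, as Lemma~\ref{lem:algebra} asks for more than an exact matching.

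\subsection{Structure of the paper}

Section~\ref{sec:tree} sets up the decomposition. Sections~\ref{sec:pot} and~\ref{sec:flow} treat the two types of block and prove Theorem~\ref{thm:feas}, using Theorem~\ref{thm:sides}, which is proved in Section~\ref{sec:sides}. Section~\ref{sec:opt} proves Theorems~\ref{thm:opt} and~\ref{thm:approx}. Appendix~\ref{app} derives our form of the decomposition from the literature.

\section{Reducing to a tree of blocks}\label{sec:tree}

Fix $G$ and let $K\coloneqq|G|$. A \emph{constant} is a number that depends only on $G$. We write $[\,\cdot\,]$ for the indicator of a statement. By the pigeonhole principle for partial sums, every sequence of $K$ elements of $G$ has a non-empty subsequence with sum zero.

A sum of vectors is \emph{conformal} if no two summands have opposite signs in any coordinate. A lattice $L\subseteq\Z^E$ is \emph{regular} if each of its vectors is a conformal sum of $\{0,\pm1\}$-vectors of $L$; a \emph{conformal decomposition} always means such a sum. The regular lattices are exactly the integer kernels of TU matrices~\cite{Tut}. Examples are the circulations and the potential differences of a digraph. Let
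\[
\A\coloneqq\{p\in\Z^3\colon p_1+p_2+p_3=0\},\qquad \D\coloneqq\{\e_a-\e_b\colon a\ne b\}\subseteq\A .
\]
Each vector of $\A$ is a conformal sum of vectors of $\D$ in exactly one way, up to order.

\subsection{Blocks and systems}

\begin{definition}
A \emph{coupling} is a lattice of tuples $(p^1,\dots,p^N,p)\in\A^{N+1}$ of one of three kinds. The first two are given by a node set $V$, terminals $v^i_1,v^i_2,v^i_3\in V$ for each $i$, and terminals $s_1,s_2,s_3\in V$.
\begin{enumerate}
\item In a \emph{flow coupling}, each triple consists of distinct nodes, and the tuples are those with
$\sum_{(i,a)\colon v^i_a=v}p^i_a=\sum_{a\colon s_a=v}p_a$ for all $v\in V$.
\item In a \emph{potential coupling}, the triples form a connected hypergraph on $V$, and the tuples are those of the form
$p^i_a=y(v^i_{a+2})-y(v^i_{a+1})$, $p_a=y(s_{a+2})-y(s_{a+1})$ with $y\in\Z^V$. The index $a$ is always read modulo $3$.
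\item A \emph{small coupling} is a regular lattice with $N\le10$ on which $p_3=0$.
\end{enumerate}
\end{definition}

All couplings are regular. To see this, replace each triple by a star in (i) and by a triangle in (ii).

\begin{definition}
A \emph{system} has a lattice $L$, and the last three coordinates of $z\in L$ form its \emph{position} $\partial z\in\A$. It is either a \emph{leaf}, with $L=\{(x,-x,0)\colon x\in\Z\}$ for a variable $x$, or a \emph{block}. A block consists of a coupling and of $N$ systems with lattices $L_1,\dots,L_N$, its \emph{children}. Its lattice is
\[
L=\{(z^1,\dots,z^N,p)\colon z^i\in L_i,\ (\partial z^1,\dots,\partial z^N,p)\text{ is in the coupling}\}.
\]
Every coordinate has integer bounds that allow the value $0$. Every leaf variable has a label and a cost, which define linear maps $\gamma$ and $c$ on $L$. A \emph{solution} is a vector of $L$ within the bounds.
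\end{definition}

By induction, the lattice of a system is regular. Indeed, conformally decompose each $z^i$ and the tuple of positions. Both decompositions split $\partial z^i$ into the same vectors of $\D$, so their summands can be matched. Summands of $z^i$ with position $0$ are extended by zeros.

Seymour's theorem, as refined by Aprile and Fiorini~\cite{AF}, gives the following (see Appendix~\ref{app}).

\begin{proposition}\label{prop:tree}
Given a TU matrix $M$, one can compute in polynomial time the blocks of a system whose position is identically zero and whose lattice, projected to the leaf variables, is the integer kernel of $M$ up to sign changes of variables.
\end{proposition}

Consider a GCTU problem. We may assume that its relaxation has an optimal solution: if the relaxation is unbounded, then the problem is unbounded as soon as it is feasible. Compute an integral LP optimum $x^0$ in strongly polynomial time~\cite{Tar}. Apply Proposition~\ref{prop:tree} to $(T\ {-I})$, with variables $(x-x^0,T(x-x^0))$, upper bounds $b-Tx^0$ on the second part, and target $r-\gamma^\top x^0$.

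We next use the proximity argument of~\cite{NSZ}. Conformally decompose a feasible $z\in L$. Every partial sum satisfies the inequalities, so every summand has non-negative cost. We can thus delete sets of summands with total label zero until fewer than $K$ remain. Hence restricting all coordinates to $[-K,K]$ preserves feasibility and the optimal value. From now on, the input is a system with bounds in $[-K,K]$.

\subsection{Patterns and their shapes}

For a system, let $P$ be the set of points in the real span of $L$ that satisfy the bounds, and let $\Pi\coloneqq\partial P$ be its \emph{shape}. By regularity, $P$ and its fibers over integer points are integral polytopes, and the edges of $P$ are parallel to $\{0,\pm1\}$-vectors. So $\Pi$ is a lattice polygon, possibly degenerate, with edge directions in $\D$. It is therefore described by lower and upper bounds on $p_1,p_2,p_3$.

The \emph{pattern} $\pi$ maps each $q\in\Pi\cap\A$ to the non-empty set of labels of solutions at position $q$. Computing a pattern includes computing one solution for each pair of a position and a label. For a face $F$ of $\Pi$, possibly $\Pi$ itself, let $P(F)$ be its preimage in $P$, and let $L(F)$ be the lattice of vectors of $L$ parallel to the affine hull of $P(F)$. Objects that belong to child $i$ carry the index $i$.

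\begin{lemma}\label{lem:basic}
Every system has the following properties.
\begin{enumerate}
\item Let $z,z'$ be solutions, and let $d\in\A$ lie coordinatewise between $0$ and $\partial z'-\partial z$. Then there is $C\in L$ with $\partial C=d$ such that $z+C$ and $z'-C$ are solutions.
\item If $d\in\D$ is parallel to a face $F$, then $d=\partial C$ for some $C\in L(F)$.
\item If $q\in\A$ lies in the relative interior of $F$, then $\{C\in L(F)\colon\partial C=0\}$ is generated by differences of solutions at position $q$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), conformally decompose $z'-z$. By uniqueness of decompositions in $\A$, some partial sum has position $d$. Applying (i) to the ends of an edge gives (ii) for edges. If $F$ is two-dimensional, the directions of two non-parallel edges generate $\A$, and (ii) follows.

For (iii), the fiber $Q$ over $q$ meets the relative interior of $P(F)$, so each such $C$ is parallel to $Q$. Fix a solution $z\in Q$, and let $S$ be the sum of $z'-z$ over all solutions $z'\in Q$. The direction $S$ points from $z$ into the relative interior of $Q$. Hence $jS+C$ is a feasible direction at $z$ for a large integer $j$. Each summand $C'$ of a conformal decomposition of $jS+C$ then satisfies $z+C'\in Q$.
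\end{proof}

Part (i) is a form of the averaging lemma of~\cite{NSZ}.

\section{GCTUF on potential blocks}\label{sec:pot}

\begin{theorem}\label{thm:pot}
The pattern of a potential block can be computed from the patterns of its children in polynomial time.
\end{theorem}

We begin with a reduction that applies to every block and also respects costs. For each child $i$ and position $q$, fix a cheapest solution at $q$ as the \emph{default}. Let $f_i(q)$ be its cost and $g_i(q)$ its label. If $K$ children deviate from their defaults in a solution of the block, then a non-empty set of them can be reset to their defaults without changing the label or increasing the cost. So we may guess the fewer than $K$ deviating children with their positions and labels, and shrink their shapes to points. For a given position $p$ and label $g$, this leaves polynomially many problems of the form
\begin{equation}\label{eq:default}
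\min\Big\{\sum_i f_i(p^i)\colon p^i\in\Pi_i,\ (p^1,\dots,p^N,p)\text{ is in the coupling},\ \sum_i g_i(p^i)=g\Big\}.
\end{equation}

In a potential block, fix $y=0$ at one node, and let $\Y$ be the set of $y\in\Z^V$ that induce the position $p$ and positions $p^i\in\Pi_i$. This set is defined by difference constraints. It is thus closed under the coordinatewise minimum $\wedge$ and maximum $\vee$, and its vectors have entries of absolute value at most $K|V|$. Let $\Gamma(y)\coloneqq\sum_ig_i(p^i)$.

We follow the minimality argument of~\cite[Section 3]{NNSZ}. In place of the pigeonhole principle, we use a Ramsey argument familiar from polynomials modulo composite numbers (cf.~\cite{BBR}).

\begin{proof}[Proof of Theorem~\ref{thm:pot}]
Let $y\in\Y$ be minimal with $\Gamma(y)=g$. Let $y^1,\dots,y^h$ be the maximal elements of $\Y$ strictly below $y$. The maximum of any two of them is $y$, so the sets $S_j\coloneqq\{v\colon y^j(v)<y(v)\}$ are disjoint. For $I\subseteq\{1,\dots,h\}$, put $y^I\coloneqq y\wedge\bigwedge_{j\in I}y^j$. The terminals of a child meet at most three sets $S_j$, so there are $a_J\in G$ with
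\[
\Gamma(y^I)=g+\sum_{J\subseteq I,\ 1\le|J|\le3}a_J\qquad\text{for all }I.
\]
If $h$ exceeds a suitable constant, Ramsey's theorem gives a set $I$ of size $6K$ on which $a_J$ depends only on $|J|$. As $K$ divides $\binom{6K}{j}$ for $j=1,2,3$, we get $\Gamma(y^I)=g$, contradicting minimality.

So $h$ is bounded by a constant. Let $U$ contain one node of each $S_j$. Every element of $\Y$ strictly below $y$ lies below some $y^j$, and hence differs from $y$ on $U$. Thus $y$ is the least element of $\Y$ with its values on $U$. We enumerate $U$ and these values, and compute each least element by shortest paths.
\end{proof}

\section{GCTUF on flow blocks and a proof of Theorem~\ref{thm:feas}}\label{sec:flow}

\begin{theorem}\label{thm:flow}
The pattern of a flow block can be computed from the patterns of its children in randomized polynomial time.
\end{theorem}

\subsection{Detecting flows algebraically}

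A \emph{network} is a loopless digraph with unit capacities and integer node supplies. Flows are integral unless stated otherwise. A \emph{test} is the indicator that a flow $x$ satisfies a constant number of linear equations with polynomially bounded integer coefficients. The next lemma is a variant of the determinant method for exact matching~\cite{MVV,CGM}.

\begin{lemma}\label{lem:algebra}
Let $\F$ be $\mathbb{Q}$ or a fixed finite field. Given a network and an explicit $\F$-linear combination $\Phi$ of tests, one can find a flow $x$ with $\Phi(x)\ne0$ in randomized polynomial time, if there is one.
\end{lemma}

\begin{proof}
Form a bipartite graph with the arcs on one side, and with $|\delta^+(v)|-b_v$ copies of each node $v$ on the other, where $b_v$ is the supply. (If one of these numbers is negative or the sides differ in size, there is no flow.) Join each arc to all copies of its two ends. A perfect matching $M$ defines a flow $x^M$, consisting of the arcs matched to their heads, and every flow arises in this way. With one indeterminate $\xi_f$ per edge, consider
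\[
Z(\xi)\coloneqq\sum_M\operatorname{sgn}(M)\,\Phi(x^M)\prod_{f\in M}\xi_f .
\]
Different matchings give different monomials, so $Z\neq0$ exactly if the desired flow exists.

We can evaluate $Z$ one test at a time. For a test with equations $w_j^\top x=\beta_j$, take the symbolic biadjacency matrix, and multiply the entries joining an arc $e$ to copies of its head by $\prod_j\eta_j^{w_j(e)}$. The contribution of the test is the coefficient of $\prod_j\eta_j^{\beta_j}$ in the determinant. We obtain it by interpolation in the constantly many variables $\eta_j$. Evaluation at a random point now decides whether $Z\ne0$; for finite $\F$, we work in an extension of polynomial size. Deleting edges as long as $Z$ stays non-zero leaves a suitable matching.
\end{proof}

A \emph{gadget} is a network with three terminals at which flow conservation is not imposed. The position $\partial x\in\A$ of a gadget flow is the vector of net outflows at the terminals plus a fixed integer offset. Suppose that we replace the children of a flow block by gadgets and prescribe $p$. We then obtain a network whose flows are the tuples of gadget flows with $(\partial x^1,\dots,\partial x^N,p)$ in the coupling.

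\subsection{Making a pattern linear along its boundary}\label{sec:gadget}

Number $\D$ cyclically as $d_1,\dots,d_6$, with indices modulo $6$, so that $d_{k-1}+d_{k+1}=d_k$ and $d_{k+3}=-d_k$. The six faces of a shape $\Pi$ on which some coordinate is maximal or minimal are its \emph{sides}. They can be written as
\[
F_k=[q_k,q_{k+1}]\quad\text{with}\quad q_{k+1}=q_k+\ell_kd_k,\quad \ell_k\in\Z_{\ge0}.
\]
Their union is the \emph{boundary}, which is all of $\Pi$ if $\dim\Pi\le1$. Since the boundary closes up,
\[
\ell_1-\ell_4=\ell_3-\ell_6=\ell_5-\ell_2\eqqcolon t .
\]
We shift the numbering so that $t\ge0$. The following result is proved in Section~\ref{sec:sides}.

\begin{theorem}\label{thm:sides}
If the shape of a system has $t>0$, then there are $C_k\in L(F_k)$ with $\partial C_k=d_k$, for $k\in\{1,3,5\}$, such that $C_1+C_3+C_5=0$.
\end{theorem}

Up to translation, $\Pi$ is the Minkowski sum of $t$ triangles with edge vectors $d_1,d_3,d_5$ and of $\ell_k$ segments $[0,d_k]$ for each $k\in\{2,4,6\}$. A segment is realized by an arc between two terminals. A triangle is realized by a \emph{tripod}. Depending on the orientation of the triangle, this is a source of supply $1$ with an arc to each terminal, or a sink of demand $1$ with an arc from each terminal. Putting all these components on the same terminals gives the \emph{plain gadget} of $\Pi$.

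Let $m\coloneqq\min\{\ell_2,\ell_4,\ell_6\}$. The \emph{ring gadget} of $\Pi$ arises from the plain gadget by replacing $m$ arcs of each of the three directions by one component, the \emph{ring}. The ring has $6m$ special arcs called \emph{lanes}, indexed by $j\in\Z/6m\Z$. If $d_j=\e_a-\e_b$, then the tail of lane $j$ is entered by a single arc, from terminal $a$, and its head is left by a single arc, to terminal $b$. The directions $d_j$ and $d_{j+1}$ share either $a$ or $b$, and lanes $j$ and $j+1$ accordingly share their tail or their head. Thus the lanes form one undirected cycle of length $6m$.

A flow of the ring is a set of pairwise non-consecutive lanes, and its position is the sum of their directions. Each terminal has $m$ outgoing and $m$ incoming arcs, so $|p_a|\le m$, and the six points $md_j$ are attained. Hence the ring realizes the hexagon with all side lengths $m$, just as the removed arcs did. By flow integrality, the positions of either gadget, with a suitable offset, are exactly the points of $\Pi\cap\A$.

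\begin{lemma}\label{lem:gadget}
Consider a system with shape $\Pi$ and pattern $\pi$, and a subgroup $H$ of $G$. Call a position $q$ \emph{rigid} if $\pi(q)$ lies in a single coset $\bar\pi(q)\in G/H$.
\begin{enumerate}
\item If a position off the boundary is rigid, then all positions are rigid and $\bar\pi$ is affine.
\item Every flow of the ring gadget at a boundary position uses at least $m$ lanes. Every boundary position has a flow with exactly $m$ lanes; we call these flows \emph{tight}.
\item There is an affine function $\varphi(x)=\varphi_0+\sum_e\varphi_ex_e$ with coefficients in $G/H$ such that $\varphi(x)=\bar\pi(\partial x)$ for every tight flow $x$ at a rigid position.
\end{enumerate}
\end{lemma}

\begin{proof}
We read all labels modulo $H$. Call a face $F$ \emph{rigid} if $\gamma(C)=0$ for all $C\in L(F)$ with $\partial C=0$. On a rigid face, the label of a solution is an affine function of its position. By Lemma~\ref{lem:basic}~(iii), a face is rigid if its relative interior contains a rigid position. This proves (i). For a rigid side $F_k$ with $\ell_k>0$, let $\sigma_k$ be the common label of all $C\in L(F_k)$ with $\partial C=d_k$.

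A flow has its position on a side exactly if each component maximizes, or minimizes, the corresponding coordinate $p_a$. In the ring, this forces flow through all $m$ tails, or all $m$ heads, attached to terminal $a$. Exactly $m$ lanes are used if each of these nodes uses one of its two lanes and no other lane is used. These choices give all positions on that side of the hexagon, which proves (ii).

For (iii), give each component a cyclic sequence of \emph{states}: the two flow values of an arc, the three arcs of a tripod, or the $6m$ lanes of the ring. Passing to the next state changes the position by some $d_k$, and we call this a \emph{$k$-step}. An arc has steps $k$ and $k+3$ for some $k$, a tripod has steps $1,3,5$, and the ring has $m$ steps of each kind. In total there are $\ell_k$ many $k$-steps. The tight flow at $q_k$ is unique, and the tight flows on $F_k$ arise from it by performing an arbitrary subset of the $k$-steps.

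We will choose solutions $z_k$ at $q_k$, and a value in $G/H$ for every step, such that
\begin{enumerate}[label=(\alph*)]
\item the values on each component sum to zero;
\item the values of the $k$-steps sum to $\gamma(z_{k+1})-\gamma(z_k)$;
\item if $F_k$ is rigid, then every $k$-step has value $\sigma_k$.
\end{enumerate}
This suffices. By (a), the step values are differences of values assigned to the states, so some affine $\varphi$ changes by the given value in every step. Normalize it to be $\gamma(z_1)$ on the tight flow at $q_1$. By (b), it equals $\gamma(z_k)$ on the tight flow at each $q_k$. Any other rigid boundary position lies in the relative interior of a rigid side, and is covered by (c). Note that on a rigid side, (c) implies (b).

\emph{Case 1: $m\ge1$.} Choose the $z_k$ arbitrarily. We first satisfy (a) and (c) on every arc and tripod. This is possible if one of its steps belongs to a non-rigid side, so suppose that none does. For a tripod, Theorem~\ref{thm:sides} gives the required identity $\sigma_1+\sigma_3+\sigma_5=0$. For an arc with steps $k$ and $k+3$, where $k$ is even, we have $\ell_k>m$. So $\ell_k>\ell_{k+2}$ or $\ell_k>\ell_{k-2}$, and $d_k$ occurs in the conformal decomposition of one of
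\begin{align*}
q_{k+3}-q_k&=(\ell_k-\ell_{k+2})d_k+(\ell_{k+1}+\ell_{k+2})d_{k+1},\\
q_{k+1}-q_{k+4}&=(\ell_k-\ell_{k-2})d_k+(\ell_{k-1}+\ell_{k-2})d_{k-1}.
\end{align*}
Lemma~\ref{lem:basic}~(i), applied to the two corners in question, gives $C\in L(F_k)\cap L(F_{k+3})$ with $\partial C=d_k$. Hence $\sigma_k+\sigma_{k+3}=0$, as required.

The ring has steps of all six kinds, so we can choose their values to satisfy (b) and (c). Summing (b) over all $k$ then gives (a) for the ring. Here we use that the lanes form a single cycle.

\emph{Case 2: $m=0$.} After an even shift of the numbering, $\ell_2=0$ and $\ell_5=t$. Choose solutions $z\coloneqq z_2=z_3$, $z_5$, and $z_6$, together with conformal decompositions of $z_5-z$ and $z_6-z$. If $t=0$, take $z_5=z_6$ and the same decomposition twice. By changing $z_5$ and $z_6$, we may assume that no summand has position $0$. We have
\[
q_5-q_3=\ell_3d_3+\ell_4d_4\qquad\text{and}\qquad q_6-q_2=\ell_6d_3+\ell_1d_4 .
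\]
Each of the $\ell_4$ summands $C$ of $z_5-z$ with position $d_4$ lies in $L(F_1)\cap L(F_4)$, because $z+C$ and $z_5-C$ are solutions. Assign these summands to the $\ell_4$ arcs with steps $4$ and $1$, with step values $\gamma(C)$ and $-\gamma(C)$, and let $z_4$ be $z_5$ minus their sum. Likewise, the $\ell_6$ summands $C$ of $z_6-z$ with position $d_3$ lie in $L(F_3)\cap L(F_6)$. Assign them to the arcs with steps $3$ and $6$, with values $\gamma(C)$ and $-\gamma(C)$, and let $z_1$ be $z_6$ minus their sum.

Now (a) and (c) hold on all arcs, and (b) holds for even $k$. If $t=0$, then (b) also holds for odd $k$, as both decompositions agree. If $t>0$, then (b) prescribes the total value $r_k$ of the $k$-steps of the tripods, for $k\in\{1,3,5\}$. Here $r_1+r_3+r_5=0$, and $r_k=t\sigma_k$ if $F_k$ is rigid. If all three sides are rigid, we use the values $\sigma_k$ and Theorem~\ref{thm:sides}. Otherwise, fix a non-rigid one, satisfy (b) and (c) on the other two, and let (a) determine the remaining values.
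\end{proof}

\subsection{Proofs of Theorems~\ref{thm:flow} and~\ref{thm:feas}}

\begin{proof}[Proof of Theorem~\ref{thm:flow}]
Fix a position $p$ within the bounds of the block. Since all bounds lie in $[-K,K]$, there are only constantly many pairs $(\pi,q)$ of a pattern and a position, say $\kappa$. The algorithm enumerates all sets $J$ of at most $2K\kappa$ children, together with positions for them. These children are fixed at their positions. The others are \emph{free}, and are replaced by their ring gadgets.

Children with the same pattern have the same gadget. For each pattern and each arc of its gadget, define a \emph{counter}: the total flow on the copies of this arc in the free children with that pattern. There are constantly many counters, and we enumerate their values as well. Let $n_{\pi,q}(x)$ be the number of free children with pattern $\pi$ that are at position $q$ under the flow $x$. Apply Lemma~\ref{lem:algebra} over $\mathbb{Q}$ to
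\[
\Phi(x)\coloneqq[\text{the counters have the enumerated values}]\cdot\prod_{(\pi,q)}\ \prod_{j=1}^{K-1}\big(n_{\pi,q}(x)-j\big).
\]
Each $n_{\pi,q}$ is a sum of tests, and the product has constantly many factors, so $\Phi$ expands into polynomially many tests. Whenever a flow is returned, with child positions $\hat p^i$, compute the sumset $S\coloneqq\sum_i\pi_i(\hat p^i)$ over all children. Record its elements together with corresponding solutions.

We show that the label $g$ of an arbitrary solution at $p$ gets recorded. Group the children into classes by their pattern and their position in this solution. Let $J$ contain all classes with fewer than $2K$ members, and $K$ members of every other class. Represent the positions of the free children by a flow $x^*$, using tight flows at boundary positions. Consider the iteration with this $J$, these positions, and the counters of $x^*$. Each $n_{\pi,q}(x^*)$ is zero or at least $K$, so $\Phi(x^*)\ne0$, and some flow $\hat x$ is returned.

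Call $(\pi,q)$ \emph{occupied} if $n_{\pi,q}(x^*)>0$ or $n_{\pi,q}(\hat x)>0$. Let $H$ be the subgroup generated by the sets $\pi(q)-\pi(q)$ over all occupied pairs. For each occupied pair, at least $K$ children with pattern $\pi$ have $\hat p^i=q$: in the first case they lie in $J$, and in the second they exist because $\Phi(\hat x)\ne0$. The sum of $K$ copies of $\pi(q)$ is a full coset of the subgroup generated by $\pi(q)-\pi(q)$. Therefore $S+H=S$.

It remains to show that the free children with a given pattern $\pi$ contribute the same total modulo $H$ under $x^*$ and under $\hat x$. All their positions are rigid with respect to $H$. If one of these positions is off the boundary, then by Lemma~\ref{lem:gadget}~(i), the contribution of each child is an affine function of its gadget flow. Otherwise, all their flows in $x^*$ are tight. The counters determine the total number of lanes used, so by Lemma~\ref{lem:gadget}~(ii), all their flows in $\hat x$ are tight too. The contributions are then given by the affine function of Lemma~\ref{lem:gadget}~(iii). In both cases, equal counters give equal totals. Hence $g\in S+H=S$.
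\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:feas}]
Compute all patterns from the leaves upwards. Use enumeration for leaves and small blocks, and Theorems~\ref{thm:pot} and~\ref{thm:flow} for the other blocks. Then look up the target in the pattern of the root. There are polynomially many randomized steps, and repetition makes their total failure probability small. Once the LP has been solved and the bounds truncated, the running time depends only on the dimensions of $T$.
\end{proof}

\section{Three long sides and a proof of Theorem~\ref{thm:sides}}\label{sec:sides}

We use induction on the height of the system. Let $\lo_a$ and $\hi_a$ be the minimum and maximum of $p_a$ on $\Pi$. Negating the system if necessary, we may assume that $F_1,F_3,F_5$ are, in some order, the sides $E_a\coloneqq\{p\in\Pi\colon p_a=\hi_a\}$. The side $E_1$ has length $-\hi_1-\lo_2-\lo_3$, and the opposite side has length $\lo_1+\hi_2+\hi_3$. So the hypothesis reads
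\begin{equation}\label{eq:t}
t=-\sum_{a=1}^3(\hi_a+\lo_a)>0,
\end{equation}
and we seek $C_a\in L(E_a)$ with $\partial C_a=\e_{a+1}-\e_{a+2}$ and $C_1+C_2+C_3=0$.

As $\Pi$ is two-dimensional, the system is a flow block or a potential block. We move the bounds on its own position to three new leaves. These are pendant edges at the terminals of a flow block, or edges between the terminals of a potential block. This only duplicates coordinates, and afterwards all bounds belong to children.

Let $F^i$ be the smallest face of $\Pi_i$ that contains the positions of child $i$ in all points of $P$. Define $E^i_a\subseteq F^i$ in the same way from $P(E_a)$.

\begin{observation}\label{obs:lift}
If $C=(C^1,\dots,C^N,p)\in L$ has $p_a=0$ and $C^i\in L_i(E^i_a)$ for all $i$, then $C\in L(E_a)$.
\end{observation}

Indeed, a relative interior point of $P(E_a)$ puts each child in the relative interior of $E^i_a$. Without changing any position, we can move its $i$th part into the relative interior of $P_i(E^i_a)$. Adding a small multiple of $C$ then keeps the point in $P(E_a)$.

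\subsection{Potential blocks}

The shape of child $i$ is described by constraints $y(v)-y(u)\le\lambda_i(u,v)$, one for each ordered pair of its terminals, where $\lambda_i(u,v)$ is the maximum of the left-hand side over $\Pi_i$. View these as arcs $(u,v)$ with lengths, and let $\rho$ be the shortest path distance. Then
\[
\hi_a=\rho(s_{a+1},s_{a+2})\qquad\text{and}\qquad-\lo_a=\rho(s_{a+2},s_{a+1}).
\]
Call $u,v$ \emph{tied} if $\rho(u,v)+\rho(v,u)=0$. Write $u\preceq_av$ if some shortest walk from $s_{a+1}$ to $s_{a+2}$ visits $u$ and then $v$, where $u=v$ is allowed. This is a preorder on the set $I_a$ of nodes that lie on such walks. The implicit equalities of a system of difference constraints are the arcs on cycles of length zero. So the constraint $(u,v)$ of child $i$ is tight on all of $P$ exactly if $\lambda_i(u,v)=\rho(u,v)$ and $u,v$ are tied. It is tight on all of $P(E_a)$ exactly if $\lambda_i(u,v)=\rho(u,v)$ and either $u,v$ are tied or $u\preceq_av$.

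We claim that
\begin{equation}\label{eq:nocross}
\text{there are no }u\in I_{a+1}\text{ and }v\in I_{a+2}\text{ with }u\preceq_av .
\end{equation}
Otherwise, say for $a=3$, there are shortest walks $s_1\to u\to v\to s_2$, $s_2\to u\to s_3$, and $s_3\to v\to s_1$. Their pieces can be rearranged into walks $s_1\to u\to s_3$, $s_3\to v\to s_2$, and $s_2\to u\to v\to s_1$. This gives $-\sum_a\lo_a\le\sum_a\hi_a$, contradicting~\eqref{eq:t}.

Give $u\in I_a$ the color $a+1$ if $u\preceq_av$ for some $v\in I_{a+2}$, and the color $a+2$ otherwise. This is consistent: by~\eqref{eq:nocross}, no node lies in all three sets, and both rules give color $a+2$ to a node of $I_a\cap I_{a+1}$. Give all remaining nodes color $1$. Then $s_a$ has color $a$, no node of $I_a$ has color $a$, and tied nodes have equal colors. Moreover, $u\preceq_av$ is impossible if $u$ has color $a+2$ and $v$ has color $a+1$.

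Let $y_a$ be the indicator vector of color $a$. It induces the position $\e_{a+1}-\e_{a+2}$ of the block, and positions $d^i_a\in\D\cup\{0\}$ of the children with $\sum_ad^i_a=0$. It takes equal values at the two ends of every constraint that is tight on $P(E_a)$, so $d^i_a$ is parallel to $E^i_a$. By Observation~\ref{obs:lift}, it suffices to find, for each child, vectors $C^i_a\in L_i(E^i_a)$ with positions $d^i_a$ and sum zero.

If $E^i_b=F^i$ for some $b$, choose the other two vectors by Lemma~\ref{lem:basic}~(ii). Their negated sum lies in $L_i(F^i)$ and serves as $C^i_b$. This covers every child with two terminals of the same color $b$, because at most one of its terminals lies in $I_b$.

Otherwise, the child has a terminal $u_a$ of each color $a$, and $E^i_a\ne F^i$ for all $a$. By the properties of the coloring, the only constraint tight on $E^i_a$ is $(u_{a+1},u_{a+2})$, and $u_{a+1}\preceq_au_{a+2}$. Hence
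\begin{align*}
\hi_a&=\rho(s_{a+1},u_{a+1})+\lambda_i(u_{a+1},u_{a+2})+\rho(u_{a+2},s_{a+2}),\\
-\lo_a&\le\rho(s_{a+2},u_{a+2})+\lambda_i(u_{a+2},u_{a+1})+\rho(u_{a+1},s_{a+1}).
\end{align*}
Subtracting and summing over $a$ gives $0<t\le\sum_a\big(\lambda_i(u_{a+2},u_{a+1})-\lambda_i(u_{a+1},u_{a+2})\big)$. As in~\eqref{eq:t}, this says that the three alternating sides $E^i_a$ of $\Pi_i$ are longer than the sides opposite to them. The induction hypothesis provides the vectors $C^i_a$, up to a common sign.

\subsection{Flow blocks}

Replace each child $i$ by the plain gadget of $F^i$, and leave the position of the block free. The fractional flows of the resulting network yield the same tuples of positions as $P$. Some such tuple lies in the relative interior of every $F^i$, so some flow is \emph{interior}, that is, strictly between $0$ and $1$, on every arc. As no $p_a$ is constant, $s_1,s_2,s_3$ lie in one connected component, to which we restrict attention. For a node set $X$, let
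\[
h_X(x)\coloneqq\sum_{e\in\delta^+(X)}(1-x_e)+\sum_{e\in\delta^-(X)}x_e\ \ge0 .
\]
By flow conservation, $h_X$ is a constant minus $\sum_{a\colon s_a\in X}p_a$.

\subsubsection*{Three minimum cuts}

Fix $a$, and let $\bar x$ be a relative interior point of the set of fractional flows with $p_a=\hi_a$. In its residual digraph, identify $s_{a+1}$ and $s_{a+2}$ to a node $\bar s$. Let $X_a$ be the set of nodes that cannot reach $\bar s$. Then $s_a\in X_a$ and $h_{X_a}(\bar x)=0$, so $h_{X_a}=\hi_a-p_a$.

The set $Y$ of nodes reachable from $\bar s$ also has $h_Y(\bar x)=0$. It contains $s_a$, since otherwise $\bar x$ would minimize $p_a$. Thus $h_Y$ vanishes on all flows, including an interior one, and $Y$ contains all nodes. So the nodes outside $X_a$ are strongly connected in the residual digraph. By the choice of $\bar x$, it is interior on every arc with both ends outside $X_a$.

Consider a child $i$ with terminals $u,v\notin X_a$ and third terminal $w$. The center of a tripod has a residual arc to at least one terminal, and to at least two if it is a source. So if $w\notin X_a$, the whole gadget lies outside $X_a$. If $w\in X_a$, its sources still lie outside $X_a$. Its sinks then lie in $X_a$, because a sink outside $X_a$ would receive its whole unit from $w$ and have a residual arc only to $w$. Hence every component of the gadget maximizes the outflow of $w$, and is interior on all arcs that this leaves undetermined. We conclude:
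\begin{equation}\label{eq:faces}
E^i_a=\begin{cases}F^i&\text{if }w\notin X_a,\\
\text{the face of $F^i$ maximizing the coordinate of $w$}&\text{if }w\in X_a.\end{cases}
\end{equation}

A \emph{link} from $u$ to $v$ is an undirected path between two terminals of a gadget that consists of one arc, or of two arcs of a tripod. A \emph{lift} of it is a vector of $L_i$ with position $\e_u-\e_v$. If a link avoids $X_a$, this direction is parallel to $E^i_a$. The faces in~\eqref{eq:faces} are nested. So by Lemma~\ref{lem:basic}~(ii), every link has a lift that lies in $L_i(E^i_a)$ for all $a$ such that the link avoids $X_a$. We call such a lift \emph{good}.

\subsubsection*{Finding a path}

Let $Z$ be the connected component of $s_1$ after deleting $X_2\cup X_3$, and let $\bar Z$ be its complement. Then $h_{\bar Z}-p_1$ is a constant, which is at least $-\lo_1$. Therefore $h\coloneqq h_{X_2}+h_{X_3}-h_{\bar Z}$ is constant on all flows, and
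\[
h\le\hi_2+\hi_3+\lo_1=\ell-t<\ell,
\]
where $\ell$ is the length of $E_1$. Each arc between $Z$ and $\bar Z$ has an end in $X_2\cup X_3$, so each term of $h_{\bar Z}$ cancels a term of $h_{X_2}+h_{X_3}$. Thus $h$ is a sum of terms $x_e$ and $1-x_e$. These involve all arcs crossing $X_2$ or $X_3$, except those that join $Z$ to a node in exactly one of the two sets.

Take integral flows $x,x'$ at the two ends of $E_1$, with $\partial x'-\partial x=\ell(\e_2-\e_3)$. The difference $x'-x$ contains $\ell$ arc-disjoint augmenting paths for $x$ from $s_2$ to $s_3$. They avoid $X_1$, because $x$ and $x'$ agree on the arcs crossing it. Since $h$ is constant, a path that changes a term of $h$ also lowers some term from $1$ to $0$. Fewer than $\ell$ terms equal $1$ at $x$, so some path $Q$ changes none. This path stays in $Z\cup(X_2\mathbin\triangle X_3)$ and has no arc between $X_2$ and $X_3$.

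\subsubsection*{Lifting the path}

Split $Q$ into links, and choose a good lift for each link that avoids $X_2$ or $X_3$. Any other link joins some $u\in X_2$ and $v\in X_3$ through a tripod center in $Z$. The third terminal $w$ lies in $Z$, because $Z$ is connected. The center is a source, as a sink would lie in $X_2$.

A source tripod realizes a translate of $\operatorname{conv}\{-\e_1,-\e_2,-\e_3\}$. So $F^i=\Pi_i$, and the sides of $\Pi_i$ on which a coordinate is maximal are its long sides. By~\eqref{eq:faces} and the induction hypothesis, there are
\[
D\in L_i(E^i_3),\quad D'\in L_i(E^i_2)\quad\text{with}\quad\partial D=\e_u-\e_w,\quad\partial D'=\e_w-\e_v,\quad D+D'\in L_i(E^i_1).
\]
We replace the link by two steps through $w$ with lifts $D$ and $D'$, negated if $Q$ runs from $v$ to $u$.

By Observation~\ref{obs:lift}, all lifts together form a vector $C_1\in L(E_1)$ with position $\e_2-\e_3$. Each step of the resulting walk can be assigned an index $a\in\{2,3\}$ such that it avoids $X_a$ and its lift lies in $L_i(E^i_a)$. The first step has index $3$, the last has index $2$, and the index changes only at nodes of $Z$.

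At each such node, insert a detour inside $Z$ to $s_1$ and back. Use good lifts on the way to $s_1$ and their negatives on the way back. The first half of the detour gets the old index and the second half the new one. This does not change $C_1$, and now the index changes only at $s_1$. The lifts of index $3$ therefore sum to a vector of $L$ with position $\e_2-\e_1$, and those of index $2$ to a vector with position $\e_1-\e_3$. By Observation~\ref{obs:lift}, they lie in $L(E_3)$ and $L(E_2)$, respectively. Their negatives are the desired $C_3$ and $C_2$. This completes the proof of Theorem~\ref{thm:sides}.\qed

\section{Optimization for groups of prime power order}\label{sec:opt}

Let $K$ be a prime power, and let $\F$ be the prime field whose characteristic divides $K$. To prove Theorem~\ref{thm:opt}, we compute a cheapest solution for every position and label, from the leaves upwards. Leaves and small blocks are again handled by enumeration, so it suffices to solve~\eqref{eq:default} for potential blocks and flow blocks. Lemma~\ref{lem:basic}~(i) gives
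\begin{equation}\label{eq:convex}
f_i(q)+f_i(q')\ge f_i(q+d)+f_i(q'-d)\qquad\text{for all $d\in\A$ between $0$ and $q'-q$.}
\end{equation}
The assumption on $K$ enters only through the following standard fact.

\begin{lemma}\label{lem:degree}
Over $\F$, the function $[\sum_ig_i(p^i)=g]$ is a linear combination, computable in polynomial time, of products of fewer than $K$ indicators $[p^i=q]$.
\end{lemma}

\begin{proof}
Write $X^g$ for the basis elements of the group algebra $\F[G]$. The ideal spanned by the elements $X^g-1$ is nilpotent, as $(X^g-1)^K=0$. It has dimension $K-1$, so its $K$th power is zero. Now expand $\prod_i\big(1+(X^{g_i(p^i)}-1)\big)$ and take the coefficient of $X^g$.
\end{proof}

\subsection{Potential blocks}

We adapt the enumeration method of~\cite{NSuZ}. Let $\Y$ and $\Gamma$ be as in Section~\ref{sec:pot}, and let $f(y)\coloneqq\sum_if_i(p^i)$. Applying~\eqref{eq:convex} with $d$ induced by the positive part of $y'-y$ shows that $f(y)+f(y')\ge f(y\vee y')+f(y\wedge y')$. After adding a small lexicographic linear term, we may assume that $f$ is injective. Let $y^*$ minimize $f$ subject to $\Gamma=g$.

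Call $y\in\Y$ \emph{closed} if $y\le y^*$ and $y$ minimizes $f$ among the elements of $\Y$ between $y$ and $y^*$. If $y$ is closed and $w\le y^*$, then $f(w\wedge y)\le f(w)$ by submodularity. Using this twice shows that the minimum of two closed elements is closed. Every closed $y\ne y^*$ is cheaper than $y^*$, so $[\Gamma(y)=g]=[y\ge y^*]$ on closed elements.

By Lemma~\ref{lem:degree}, $[\Gamma(y)=g]$ is a linear combination of functions $[y(v)\ge j_v\text{ for all }v\in U]$ with $|U|\le3K$. On closed elements, such a function is zero or equals $[y\ge z]$, where $z$ is the least closed element satisfying its condition. The functions $[y\ge z]$ with $z$ closed are linearly independent on closed elements. Hence some term has $z=y^*$; let $U$ be its set. The minimizer of $f$ among all $y\le y^*$ that agree with $y^*$ on $U$ is closed and satisfies the condition of that term, so it is $y^*$.

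Symmetrically, there is $U'$ with $|U'|\le3K$ such that $y^*$ is the minimizer among all $y\ge y^*$ that agree with it on $U'$. If $y$ agrees with $y^*$ on $U\cup U'$, then
\[
f(y)+f(y^*)\ge f(y\wedge y^*)+f(y\vee y^*)\ge2f(y^*).
\]
So we find $y^*$ by fixing at most $6K$ coordinates in all possible ways and minimizing $f$ without the group constraint. With $y$ encoded as the set of pairs $(v,j)$ with $-K|V|\le j\le y(v)$, each of these problems is a submodular minimization over a lattice family, and can be solved in polynomial time~\cite[Section 10.3]{GLS}.

\subsection{Flow blocks}

Here we need a gadget for the costs only. Up to sign, functions satisfying~\eqref{eq:convex} are the hives of Knutson and Tao~\cite{KT}, and Alekseev, Podkopaeva, and Szenes~\cite{APS} realized hives by planar networks. We give a direct construction of the form we need.

\begin{lemma}\label{lem:cost}
For each child, one can construct a gadget of constant size with polynomially bounded integer arc costs, whose positions are the points $q\in\Pi_i\cap\A$ and whose cheapest flow at $q$ costs $f_i(q)$, up to an additive term independent of $q$.
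\end{lemma}

\begin{proof}
We may assume that $\Pi_i$ is not a point. First extend $f_i$ to a sufficiently large box in $\A$ of constant size. To do so, put the child in a flow block with a new leaf for each ordered pair of terminals. These leaves have lower bound $0$, a large upper bound, and cost $\max f_i-\min f_i$. The cost function of this system extends $f_i$ and satisfies~\eqref{eq:convex}. Write $f(u,v)$ for its value at $(K-u,K-v,u+v-2K)$, and let $h\coloneqq2K$. We realize $f$ on $\{0,\dots,h\}^2$. Attaching each terminal through a bundle of parallel arcs, with suitable supplies, then imposes the bounds that describe $\Pi_i$.

Let $\alpha_{uv}\coloneqq f(u,v)-f(u-1,v)$ and $\beta_{uv}\coloneqq f(u,v)-f(u,v-1)$. By~\eqref{eq:convex}, both are non-decreasing in $u$ and $v$, while $\beta_{uv}-\alpha_{uv}$ is non-increasing in $u$ and non-decreasing in $v$. Put
\[
\kappa_{uv}\coloneqq\alpha_{uv}-\alpha_{u,v-1}=\beta_{uv}-\beta_{u-1,v}\ge0 .
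\]
For $1\le u,v\le h$, create a \emph{cell} with an entry node, an exit node, and two parallel arcs between them, of costs $-\kappa_{uv}$ and $0$. Further arcs form \emph{row} $u$, which leads from terminal $3$ through the cells $(u,1),\dots,(u,h)$ to terminal $1$, and \emph{column} $v$, which leads from terminal $3$ through $(1,v),\dots,(h,v)$ to terminal $2$. The last arc of row $u$ costs $\alpha_{uh}$, the last arc of column $v$ costs $\beta_{hv}$, and their other arcs cost $0$.

Fix $(\bar u,\bar v)$. Send one unit along each of the first $\bar u$ rows and the first $\bar v$ columns, preferring the cheaper arc in each cell. This costs
\[
\sum_{u=1}^{\bar u}\alpha_{u0}+\sum_{v=1}^{\bar v}\beta_{0v}+\sum_{u=1}^{\bar u}\sum_{v=1}^{\bar v}\kappa_{uv}=f(\bar u,\bar v)-f(0,0).
\]
We certify optimality by a potential $\psi$, with reduced costs $\text{cost}+\psi(\text{head})-\psi(\text{tail})$. Let $(\bar\alpha,\bar\beta)\coloneqq(\alpha_{\bar u\bar v},\beta_{\bar u\bar v})$, and give the three terminals the potentials $-\bar\alpha$, $-\bar\beta$, and $0$. Associate the pair $(\alpha_{u,v-1},\beta_{u-1,v})$ with the entry of cell $(u,v)$, and $(\alpha_{uv},\beta_{uv})$ with its exit. A node with pair $(\alpha,\beta)$ gets
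\[
\psi\coloneqq\max\{0,\min\{\alpha-\bar\alpha,\ \beta-\bar\beta\}\}.
\]
Between consecutive cells of a row, $\alpha$ is constant and $\beta$ does not decrease. On an unused row we also have $\alpha_{uh}\ge\bar\alpha$, so all its arcs have non-negative reduced cost. On a used row, $\psi=\max\{0,\alpha-\bar\alpha\}$, because $\alpha\le\bar\alpha$ in cells with $v\le\bar v$, and $\beta-\alpha\ge\bar\beta-\bar\alpha$ in the others. As $\alpha_{u0}\le\bar\alpha$, all its arcs have non-positive reduced cost. Columns are symmetric. Across a cell, $\psi$ rises by an amount in $[0,\kappa_{uv}]$. This amount is $0$ if the cell carries two units, and $\kappa_{uv}$ if it carries none. So complementary slackness holds on every arc.
\end{proof}

To solve~\eqref{eq:default} for a flow block, insert these gadgets and apply Lemma~\ref{lem:algebra} over $\F$ to
\[
\Phi(x)\coloneqq[x\text{ has cost }\theta]\cdot\Big[\sum_ig_i(\partial x^i)=g\Big]
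\]
for each of the polynomially many possible values $\theta$. By Lemma~\ref{lem:degree}, this is a combination of polynomially many tests. The second factor depends only on the positions, so by Lemma~\ref{lem:cost}, the smallest successful $\theta$ yields an optimal solution. This proves Theorem~\ref{thm:opt}.\qed

\subsection{Proof of Theorem~\ref{thm:approx}}

Lemma~\ref{lem:red} preserves $\mathrm{OPT}$ and $\mathrm{LP}$, so we may consider a GCTU problem with $k$ inequalities. An optimal dual solution $\lambda\ge0$ satisfies $c^\top x-\mathrm{LP}=\lambda^\top s$, where $s\coloneqq b-Tx$. By Section~\ref{sec:tree}, some optimal solution has slacks $s^*_j\le K$ for all $j$ with $\lambda_j>0$.

Guess the largest $\lambda_j$ with $s^*_j>0$ and call it $\mu$, with $\mu=0$ if $s^*=0$. Then $\mu\le\lambda^\top s^*$. Impose $s_j=0$ whenever $\lambda_j>\mu$, which preserves total unimodularity. If $\mu=0$, every feasible solution is now optimal. Otherwise, let $\eta\coloneqq\varepsilon\mu/(kK)$. Obtain $\lambda'$ by rounding each $\lambda_j\le\mu$ up to a multiple of $\eta$ and setting the other entries to zero. The objective $-T^\top\lambda'/\eta$ is integral and polynomially bounded in $k$ and $1/\varepsilon$. Theorem~\ref{thm:opt} thus finds a solution with
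\[
\lambda^\top s\le\lambda'^\top s\le\lambda'^\top s^*\le\lambda^\top s^*+\eta kK\le(1+\varepsilon)\lambda^\top s^*.\tag*{\qed}
\]

\appendix
\section{Proof of Proposition~\ref{prop:tree}}\label{app}

We use the following form of Seymour's theorem, due to Aprile and Fiorini~\cite[Theorem 6 and Proposition 27]{AF}; see~\cite[Section 2]{BMS} for its computation in polynomial time. Every $3$-connected regular matroid other than $R_{10}$ is obtained by $3$-sums along the edges of a tree of pieces. The triangles used by a piece are disjoint. Each piece is graphic, or is the cographic matroid of a graph in which each of these triangles is the set of edges at a vertex of degree three.

Split the matroid of $M$ into its connected components, split these by $2$-sums into $3$-connected matroids, and apply the above. Each component becomes a tree whose pieces are of the two kinds just described, copies of $R_{10}$, or single elements. Call the shared triangles, the shared single elements, and the elements of $M$ \emph{ports}.

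A binary cycle of the matroid arises from binary cycles of the pieces that agree on the shared ports. A shared triangle is itself a cycle of both its pieces, so agreement up to complementation within the triangle is enough. Accordingly, we encode the values $(w_1,w_2,w_3)$ of a cycle on a triangle as $(w_2+w_3,w_3+w_1,w_1+w_2)\in\F_2^3$, and the value $w$ on a single element as $(w,w,0)$.

Root each tree, and create a leaf for each element of $M$. We turn each piece into a block whose coupling, reduced modulo $2$, consists of the encoded cycles of the piece.
\begin{itemize}
\item A graphic piece becomes a flow block. The $a$th terminal of a triangle is the vertex opposite to its $a$th edge. The terminals of a single edge are its two ends and a new isolated node.
\item A cographic piece becomes a potential block. A triangle with edges $vv_1,vv_2,vv_3$ has terminals $(v_1,v_2,v_3)$, and we delete $v$, which meets no other port. A single edge $vv'$ has terminals $(v,v,v')$. Connectivity can be ensured by identifying one node from each component.
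\item Every other piece becomes a small block. We take the integer kernel of a TU representation and write each coordinate $w$ as $(w,-w,0)$.
\end{itemize}
The root of each tree gets position zero, by using three new isolated terminals in a flow block or three equal terminals in a potential block. Finally, make these roots the children of one flow block in which all terminals are distinct.

Every vector in the reduction modulo $2$ of a regular lattice is the reduction of a $\{0,\pm1\}$-vector of the lattice, and a vector of $\D\cup\{0\}$ is determined up to sign by its reduction. So binary cycles that agree on the ports can be lifted to integer vectors that agree exactly, by choosing signs from the root downwards. Hence the projection $L'$ of the lattice of our system to the leaf variables reduces modulo $2$ to the cycle space of the matroid of $M$.

As a projection of a regular lattice, $L'$ is regular, so it is the integer kernel of a TU matrix that represents the same matroid. TU representations of a matroid are unique up to row operations and sign changes of columns (see~\cite[Chapter 6]{Oxl}). The signs are found by bringing both matrices into standard form for a common basis and comparing them along a spanning forest of their support.\qed

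\end{document}
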